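\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{hyp}[theo]{Assumptions}
\newtheorem{nb}[theo]{Remark}
\def\R{\mathbb R}
\def\Q{\mathcal Q}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\T{\mathcal T}
\def\RR{\mathcal R}
\def\LL{\mathbb L}
\def\Lin{\mathscr L}
\def\E{\mathbb E}
\def\m{\mathbf m}
\def\d{\,\mathrm d}
\def\ep{\epsilon}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newcommand{\step}[1]{\smallskip\noindent$\bullet$ \textit{#1}}

\begin{document}
\title[Uniqueness for diffusively driven inelastic hard spheres]{Uniqueness of the steady state of diffusively driven inelastic hard spheres beyond the quasi-elastic regime}
\author{Claude}
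\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the spatially homogeneous Boltzmann equation for inelastic hard spheres in $\R^3$, heated by a diffusive bath. We prove that the steady state is unique, radial and non-degenerate for \emph{every} constant restitution coefficient $e\in[0,1)$. Uniqueness was known only for $e$ close to $1$. For a coefficient depending on the impact velocity, we obtain uniqueness, without any smoothness assumption, whenever the coefficient varies little near the thermal speed. This covers viscoelastic spheres in both weak and strong baths. The proof rests on two inequalities for the hard-sphere collision operator in $\dot H^{-3}$ and $\dot H^{-4}$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{General setting}
This paper is about the uniqueness of the velocity distribution $F\ge0$ solving
\begin{equation}\label{steady}
\Q_e(F,F)+\mu\Delta F=0\quad\text{in }\R^3,\qquad \int F\d v=1,\qquad\int vF\d v=0 .
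\end{equation}
Here $\mu>0$ is the strength of the bath, and $\Q_e$ is the collision operator of hard spheres with restitution coefficient $e(\cdot)$. Any other mass $\varrho$ reduces to mass one on dividing $F$ and $\mu$ by $\varrho$. Two particles with velocities $v,w$ and relative velocity $u=v-w$, colliding in the direction $n\in\mathbb S^2$, leave with velocities
\[
v'=v-\beta\,(u\cdot n)n,\qquad w'=w+\beta\,(u\cdot n)n,\qquad \beta=\tfrac12\big(1+e(|u\cdot n|)\big).
\]
Let $\E$ be the average over $n$ for the probability measure $|\widehat u\cdot n|\d n/2\pi$. Under it, $|\widehat u\cdot n|^2$ is uniform on $[0,1]$. The collision operator is defined by
\begin{gather*}
\A_e\phi(v,w)=|u|\,\E\big[\phi(v')+\phi(w')-\phi(v)-\phi(w)\big],\\
\int\Q_e(F,F)\phi\d v=\frac12\iint F(v)F(w)\A_e\phi(v,w)\d v\d w .
\end{gather*}

\begin{hyp}\label{HYP}
The function $e:(0,\infty)\to[0,1)$ is such that
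\begin{enumerate}
\item $e(r)$ is non-increasing and $r\,e(r)$ is non-decreasing;
\item for some $D\ge1$, one has $1-e(2r)\le D\,(1-e(r))$ for all $r>0$.
\end{enumerate}
\end{hyp}

Constant coefficients satisfy these conditions. So do all the coefficients considered by Alonso and Lods \cite{AL}, because (2) follows from monotonicity and their hypothesis $1-e(r)\sim\mathfrak a r^\gamma$ as $r\to0$. This includes viscoelastic spheres \cite{BP}, for which $\gamma=1/5$.

A \emph{steady state} is a probability density with finite third moment which solves \eqref{steady} in the sense of distributions. The third moment is what gives a meaning to the energy balance \eqref{energy} below.

For constant $e\in(0,1)$, Gamba, Panferov and Villani \cite{GPV} constructed a steady state in the Schwartz class and left its uniqueness open. Its tails were studied in \cite{BGP}. Mischler and Mouhot \cite{MM} proved uniqueness for $e$ close to $1$. For non-constant $e$, Alonso and Lods \cite{AL} proved existence, and they proved uniqueness for small $\mu$ provided that $e\in\mathcal C^4(0,\infty)$ with bounds on $re^{(k)}(r)$, $1\le k\le4$. Stability in these regimes is treated in \cite{MM,Tr}, and uniqueness for a particle bath in \cite{BCL}. All these uniqueness theorems perturb the elastic equation. To our knowledge, uniqueness at arbitrary inelasticity was available only for Maxwell molecules, whose collision rate does not depend on $|u|$ and for which Fourier and Wasserstein distances contract \cite{BCT,BC}.

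\subsection{Scaling argument}
If $F$ is a steady state for $(e,\mu)$, then
\begin{equation}\label{scaling}
F_\lambda(v)=\lambda^3F(\lambda v)\quad\text{is a steady state for }\big(e(\lambda\,\cdot),\,\mu/\lambda^3\big).
\end{equation}
Since $|\A_e\phi|\le C\|\nabla^2\phi\|_\infty|u|^3$, any function with Lipschitz gradient can be used as a test function. The choice $\phi=|v|^2$ gives
\begin{equation}\label{energy}
\iint F(v)F(w)\psi(|u|)\d v\d w=6,\qquad \psi(r)=\frac{r^3}{2\mu}\int_0^1\big(1-e(rz)^2\big)z^3\d z .
\end{equation}
We therefore define the \emph{thermal speed} $V=V(\mu)$ by
\[
\big(1-e(V)\big)V^3=\mu .
\]
It increases continuously from $0$ to $\infty$ with $\mu$. Taking $\lambda=V$ in \eqref{scaling} reduces any pair $(e,\mu)$ to a \emph{normalized} pair, meaning one with $\mu=1-e(1)$. The constant $D$ is unchanged.

\subsection{Main results and strategy}
Write $\LL$ for the space of integrable functions having all moments finite, and define $\Lin_S$ by
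\[
\int(\Lin_Sh)\,\phi\d v=\iint h(v)S(w)\A_e\phi(v,w)\d v\d w .
\]
Then $\Q_e(F,F)-\Q_e(G,G)=\Lin_S(F-G)$ with $S=(F+G)/2$.

\begin{theo}\label{main}
For every constant $e\in[0,1)$ and every $\mu>0$, there is exactly one steady state $F$. It is radial. It is also non-degenerate: if $h\in\LL$ has zero mass and momentum and $\Lin_Fh+\mu\Delta h=0$, then $h=0$.
\end{theo}

\begin{theo}\label{variable}
For every $D\ge1$ there is $\delta=\delta(D)\in(0,1)$ with the following property. If $e(\cdot)$ satisfies Assumptions \ref{HYP} and $V=V(\mu)$ satisfies
\begin{equation}\label{osc}
e(\delta V)-e(V/\delta)\le\delta,
\end{equation}
then there is at most one steady state.
\end{theo}

A bounded monotone function has limits at $0$ and $\infty$, so \eqref{osc} holds for small and for large $V$. This gives the first part of the next statement, and the second part is immediate.

\begin{cor}\label{cor}
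Under Assumptions \ref{HYP}, there is at most one steady state
\begin{enumerate}
\item for all sufficiently small $\mu$ and for all sufficiently large $\mu$;
\item for all $\mu>0$, if $\sup e-\inf e\le\delta$ or if $r|e'(r)|\le\delta/(2\log(1/\delta))$ a.e.
\end{enumerate}
\end{cor}

The small $\mu$ case is the uniqueness theorem of \cite{AL}, without the smoothness and the power-law behaviour of $e$. Part (2) applies for instance to $e(r)=(1+\mathfrak ar^\gamma)^{-1}$ with $\gamma$ small, which takes every value in $(0,1)$.

We do not prove uniqueness for all $\mu$ under Assumptions \ref{HYP} alone. In particular, a bounded range of $\mu$ remains open for viscoelastic spheres. Moreover $\delta$ comes from a compactness argument, whereas \cite{AL} gives an explicit threshold under an additional hypothesis on $e$.

Let us describe the method. We test the equation for $h=F-G$ against $|\cdot|^3*h$. The resulting quadratic form is an average over the velocity $w$ of the collision partner, and by translation invariance it is enough to study $w=0$. For constant $e$ the problem is then invariant under rotations and dilations, so spherical harmonics and the Mellin transform diagonalize it. The form turns out to be negative whenever $h$ has zero energy. Comparing $F$ with its rotations shows that every steady state is radial. To compare two radial steady states, we dilate one of them until the energies agree. This changes $\mu$, and we control the extra term by testing against $-|\cdot|^5*h$.

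The quadratic forms attached to these kernels are of the type known as energy distances \cite{SR}. The diagonalization is the classical route to Hardy--Rellich inequalities \cite{Y}, and the positivity of the loss term is close to the result of \cite{CS}. The radial symbol $\Lambda_0$ below appears in the study of energy cascades by Ben-Naim and Machta \cite{BM}. The proof of Theorem \ref{variable} follows the general scheme of \cite{MM,AL}, namely uniform bounds followed by linearization at a limit problem. Theorem \ref{main} supplies the new limit problems.

\subsection{Organization of the paper}
Section 2 contains the two inequalities for the collision operator, and Section 3 the a priori bounds. Both theorems are proved in Section 4. Appendix A estimates the Mellin symbol, and Appendix B settles existence for $e=0$.

\subsection{Notation}
We set $\m_k(f)=\int|f||v|^k\d v$, $\nu_f=|\cdot|*f$ and $\widehat v=v/|v|$. The $L^p$ norm is $\|\cdot\|_p$, and $P_\ell$ is the Legendre polynomial of degree $\ell$. The letter $Y$ runs over a real orthonormal basis of spherical harmonics, and $\ell$ is the degree of $Y$. For constant $e$ we put
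\[
\ep=1-\beta\in[0,\tfrac12],\qquad\zeta=\beta\ep,\qquad\text{so that}\qquad\A_e|\cdot|^2=-\zeta|u|^3 .
\]
For measures with zero mass and momentum and with all moments finite, we recall that
\begin{equation}\label{cpd}
\|h\|_*^2:=\iint|u|^3h(v)h(w)=C\int\frac{|\widehat h(\xi)|^2}{|\xi|^{6}}\d\xi,\qquad
\iint|u|\,h(v)h(w)\le0,
\end{equation}
with $C>0$, where $\widehat h$ is the Fourier transform.

\section{Dissipativity properties of the collision operator}

In this section $e\in[0,1]$ is constant and $s\in\{3,4\}$. Let $K_3=|v|^3$ and $K_4=-|v|^5$. Then $(-\Delta)^sK_s=\pi c_s\delta_0$, with $c_3=96$ and $c_4=2880$. For $h\in\LL$ we study
\[
\B_s(h;w)=\int h(v)\,\A_e[K_s*h](v,w)\d v .
\]

\subsection{Collisions with a particle at rest}
Put $\T\phi(v)=\A_e\phi(v,0)$. This operator annihilates affine functions. Let $w=0$ and $x=|\widehat v\cdot n|$. Then $|w'|=\beta x|v|$, and the cosine of the angle between $w'$ and $v$ is $x$. Similarly $|v'|=\rho|v|$ with $\rho^2=1-(1-\ep^2)x^2$, and the cosine of the angle between $v'$ and $v$ is
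\[
\chi(\rho)=\frac{\rho+\ep/\rho}{1+\ep}.
\]
For $\Re p>0$ and $r=|v|$, the Funk--Hecke formula gives
\begin{gather}
\T(r^pY)=\Lambda_\ell(p)\,r^{p+1}Y,\qquad \Lambda_\ell(p)=a_\ell(p)+\beta^pb_\ell(p)-1,\label{symbol}\\
a_\ell(p)=\frac2{1-\ep^2}\int_\ep^1\rho^{p+1}P_\ell(\chi(\rho))\d\rho,\qquad b_\ell(p)=2\int_0^1x^{p+1}P_\ell(x)\d x .\notag
\end{gather}
We have $\Lambda_1(1)=0$ by conservation of momentum. Also $\Lambda_2(1)\le a_0(1)+\frac4{15}\beta-1<0$, and direct integration gives
\begin{equation}\label{values}
\Lambda_0(2)=-\zeta,\qquad\Lambda_2(2)=-\beta(1-\beta/2)\ge-\tfrac12 .
\end{equation}
On the other hand $(-\Delta)^s(r^pY)=m_\ell(p)r^{p-2s}Y$, where
\[
m_\ell(p)=\prod_{j=0}^{s-1}(\ell-p+2j)(\ell+p+1-2j).
\]
The zeros of $m_\ell$ are integers. The point $s-2$ is one of them exactly when $\ell<s$, and then $m_\ell'(s-2)=(s-1-\ell)!\,(s+\ell)!$. The following comparison is proved in Appendix A.

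\begin{lemme}\label{key}
Let $\ell\ge0$ and $p=s-2+i\tau$ with $\tau>0$. Then $\Re(1/m_\ell(p))>0$, and
\[
\Re\frac{\Lambda_\ell(p)}{m_\ell(p)}<0\quad\text{if }s=3,\qquad\quad
\Re\frac{\Lambda_\ell(p)}{m_\ell(p)}\le-\frac18\Re\frac1{m_\ell(p)}\quad\text{if }s=4 .
\]
\end{lemme}

\subsection{Mellin representation}
Set $H_Y(q)=\int h(v)|v|^qY(\widehat v)\d v$.

\begin{lemme}\label{mellin}
Let $h\in\mathcal C_c^\infty$ be orthogonal to the polynomials of degree at most $2s-5$. Let $\tilde\phi$ be $\phi=K_s*h$ minus its Taylor polynomial of degree $s-2$ at the origin. Then
\begin{equation}\label{rep}
\int h\,\T\tilde\phi\d v=\frac{\pi c_s}2\sum_{Y:\,\ell<s}\frac{\Lambda_\ell(s-2)H_Y(s-1)^2}{(s-1-\ell)!\,(s+\ell)!}
+c_s\sum_Y\int_0^\infty\Re\frac{\Lambda_\ell}{m_\ell}(s-2+i\tau)\,|H_Y(s-1+i\tau)|^2\d\tau .
\end{equation}
The same formula holds with $\T\tilde\phi$ replaced by $|v|\tilde\phi$ and $\Lambda_\ell$ by $1$.
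\end{lemme}

\begin{proof}
The vanishing moments give $\nabla^j\phi=O(r^{1-j})$ at infinity. Hence $r^j\nabla^j\tilde\phi$ is $O(r^{s-1})$ at the origin and $O(r^{s-2})$ at infinity, for every $j$. In particular the expansion $\tilde\phi=\sum_Y\phi_Y(r)Y$ converges uniformly on bounded sets, and it suffices to treat one term.

The transform $M_Y(p)=\int_0^\infty\phi_Y(r)r^{-p-1}\d r$ is holomorphic for $s-2<\Re p<s-1$. Since $(-\Delta)^s\tilde\phi=\pi c_sh$, integration by parts gives $m_\ell(p)M_Y(p)=\pi c_sH_Y(2s-3-p)$ in this strip. By Mellin inversion and \eqref{symbol},
\[
\int h\,\T(\phi_YY)\d v=\frac{c_s}{2i}\int_{\Re p=s-3/2}\frac{\Lambda_\ell(p)}{m_\ell(p)}H_Y(2s-3-p)H_Y(p+1)\d p .
\]
The factors $\Lambda_\ell$ and $H_Y$ are holomorphic and bounded near the closed strip, and $1/m_\ell=O(|p|^{-2s})$. Move the contour to $\Re p=s-2$. If $\ell<s$, the simple pole at $s-2$ contributes half its residue. On the new line the two factors $H_Y$ are complex conjugate, and changing $\tau$ into $-\tau$ conjugates the integrand. This gives \eqref{rep}. The proof for multiplication by $|v|$ is identical.
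\end{proof}

\subsection{The two inequalities}

\begin{propo}\label{H3}
Let $h\in\LL$, $h\ne0$, have zero mass, momentum and energy. Then $\B_3(h;w)<0$ for every $w\in\R^3$.
\end{propo}

\begin{proof}
The hypothesis is invariant under translations, so we may take $w=0$. If $h\in\mathcal C_c^\infty$, then $\B_3(h;0)$ is the left side of \eqref{rep}. In the first sum, the term $\ell=0$ vanishes with the energy, the terms $\ell=1$ vanish because $\Lambda_1(1)=0$, and the terms $\ell=2$ are non-positive. Thus
\[
\B_3(h;0)\le-96\sum_Y\int_0^\infty\Big(-\Re\frac{\Lambda_\ell}{m_\ell}(1+i\tau)\Big)|H_Y(2+i\tau)|^2\d\tau .
\]
The weights are positive by Lemma \ref{key}. The inequality extends to $h\in\LL$ by Fatou's lemma, on approximating $h$ in weighted $L^1$ by functions of $\mathcal C_c^\infty$ with the same vanishing moments. Finally, $H_Y(2+i\,\cdot)$ is the Fourier transform, in the variable $\log r$, of $r^5$ times the $Y$-component of $h$. So the right side vanishes only if $h=0$.
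\end{proof}

\begin{nb}
Let $f,g$ solve the elastic equation $\partial_tf=\Q_1(f,f)$, with finite moments and the same mass, momentum and energy. Then $\frac{\mathrm d}{\mathrm dt}\|f-g\|_*^2=\int(f+g)(w)\B_3(f-g;w)\d w\le0$. The homogeneous hard-sphere dynamics is thus a contraction in $\dot H^{-3}$ on each such class.
\end{nb}

\begin{propo}\label{H4}
Let $h\in\LL$ be radial with zero mass and energy, and let $J=|\cdot|^3*h$. Then $\B_4(h;w)\le\frac52\,\zeta\,J(w)^2$ for every $w\in\R^3$.
\end{propo}

\begin{proof}
By density, continuity and scaling, we may assume $h\in\mathcal C_c^\infty$ and $|w|=1$. Note that $h$ is orthogonal to all polynomials of degree at most $3$. Put $\phi=K_4*h$, $z=v-w$ and
\[
J_\ell=\int h(v)|z|^3P_\ell(\widehat z\cdot w)\d v,\qquad\text{so that } J_0=J(w).
\]

\step{First step: reduction to the loss term.}
The quadratic term of $-|z-y|^5$ in $z$ is $-5|y|^3|z|^2(1+P_2(\widehat y\cdot\widehat z))$. By symmetry about the axis $w$, the quadratic term in the Taylor expansion of $\phi$ at $w$ is therefore
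\[
-5|z|^2\big(J_0+J_2P_2(\widehat z\cdot w)\big).
\]
It contributes $-5\Lambda_0(2)J_0^2-5\Lambda_2(2)J_2^2$ to $\B_4$. To the Taylor remainder $\tilde\phi$ we apply Lemma \ref{mellin} in the variable $z$. For $\ell=1,3$, the quantity $H_Y(3)$ is a moment of order three and vanishes. The first sum in \eqref{rep} then equals $\frac52(\Lambda_0(2)J_0^2+\Lambda_2(2)J_2^2)$. Lemma \ref{key} and \eqref{values} give
\[
\B_4(h;w)\le\tfrac52\zeta J_0^2+\tfrac54J_2^2-\tfrac18N,
\]
where $N$ is the last term of \eqref{rep} with $\Lambda_\ell$ replaced by $1$. By the last assertion of Lemma \ref{mellin},
\[
N=\int h|z|\tilde\phi\d v-\tfrac52(J_0^2+J_2^2).
\]
It remains to show that $N\ge10J_2^2$.

\step{Second step: a one-dimensional formula.}
Let $\varphi(r)=\phi+5J_0r^2-c$, where $r=|v|$ and $c$ is chosen so that $\varphi(1)=0$. The function $\Phi=r\varphi$ is smooth and odd, and
\[
\Phi''=r\Delta\varphi=-30r(J-J_0),\qquad\Phi^{(8)}=2880\pi rh,\qquad\Phi(1)=\Phi''(1)=0 .
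\]
Put $\Psi=\Phi'''$ and $d=\Phi'(1)=\varphi'(1)$. The Taylor expansion above gives $\varphi''(1)=-10J_2$, while $\Phi''(1)=0$ gives $\varphi''(1)=-2d$. Hence
\[
d=5J_2,\qquad\varphi'''(1)=\Psi(1)+6d,\qquad\tilde\phi=\varphi-d\,z\cdot w+d\,|z|^2P_2(\widehat z\cdot w).
\]
Also $\int h|z|\,z\cdot w\d v=-\frac13J'(1)=\Psi(1)/90$. For large $r$, the function $r\phi$ is a polynomial of degree at most two, because the mass and energy of $h$ vanish. So $\Psi=30J_0$ for large $r$, and $\varphi'''\to0$ at infinity.

The mean of $|v-w|$ over the sphere $|v|=r$ is
\[
W(r)=1+\frac{r^2}3\quad(r\le1),\qquad W(r)=r+\frac1{3r}\quad(r\ge1).
\]
Since $W\in\mathcal C^2$ and $\Phi(1)=0$, the odd function $W\Phi$ is $\mathcal C^3$ and piecewise smooth. Four integrations by parts in $720\int hW\varphi\d v=\int_0^\infty\Phi^{(8)}W\Phi\d r$ produce no boundary term, and we obtain
\begin{equation}\label{N}
720N=\int_0^\infty\Psi'\,(W\Phi)^{(4)}\d r-8d\,\Psi(1)+72d^2-1800J_0^2 .
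\end{equation}

\step{Third step: the lower bound.}
On $(1,\infty)$ we have $(W\Phi)^{(4)}=r\Psi'+4\Psi+\frac13\varphi^{(4)}$ and $\Psi'=r\varphi^{(4)}+4\varphi'''$. Dropping the integrals of $r\Psi'^2$ and $r(\varphi^{(4)})^2$, we get
\[
\int_1^\infty\Psi'(W\Phi)^{(4)}\ge1800J_0^2-2\Psi(1)^2-\tfrac23(\Psi(1)+6d)^2 .
\]
On $(0,1)$ we have $(W\Phi)^{(4)}=W\Psi'+\frac83r\Psi+4\Phi''$, so that
\[
\int_0^1\Psi'(W\Phi)^{(4)}=\int_0^1W\Psi'^2+\tfrac43\Psi(1)^2-\tfrac{16}3\int_0^1\Psi^2 .
\]
Inserting both in \eqref{N} gives
\[
720N\ge\int_0^1\Big(1+\frac{r^2}3\Big)\Psi'^2-\frac{16}3\int_0^1\Psi^2-\frac43(\Psi(1)+6d)^2+96d^2 .
\]
The boundary values of $\Phi$ imply
\[
\int_0^1\Psi=0,\qquad\Psi(1)+6d=\int_0^1r^3\Psi',\qquad-6d=\int_0^1(r-r^3)\Psi' .
\]
By the Poincar\'e--Wirtinger and Cauchy--Schwarz inequalities,
\[
\int_0^1\Psi^2\le\frac1{\pi^2}\int_0^1\Psi'^2,\qquad(\Psi(1)+6d)^2\le\frac15\int_0^1r^2\Psi'^2,\qquad36d^2\le\frac8{105}\int_0^1\Psi'^2 .
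\]
Since $\frac4{15}<\frac13$ and $1-\frac{16}{3\pi^2}>0.45$, we conclude that
\[
720N\ge(0.45\cdot472.5+96)\,d^2\ge288\,d^2=7200J_2^2 .\qedhere
\]
\end{proof}

\section{Properties of the steady states}

We now work under Assumptions \ref{HYP}. We write $\Q_e(F,F)=\Q_e^+(F,F)-F\nu_F$, where $\int\Q_e^+(f,g)\phi=\iint f(v)g(w)|u|\,\E\phi(v')$.

\subsection{Moment estimates}
The following is a standard Povzner argument; see \cite{GPV,BGP}. We include it to cover all steady states, whatever their construction.

\begin{lemme}\label{moments}
Every steady state belongs to $\LL$. For every integer $k\ge3$ there is $C_k$, independent of $e$ and $\mu$, such that $\m_{k+1}(F)\le C_k\big(\m_1(F)\m_k(F)+\mu\,\m_{k-2}(F)\big)$.
\end{lemme}

\begin{proof}
With $x=|\widehat u\cdot n|$ we have $|w'-w|\le x|u|$ and $|v'-w|^2\le(1-\frac34x^2)|u|^2$. Therefore
\[
\E\big[|v'-w|^k+|w'-w|^k\big]\le\frac{14}{3(k+2)}|u|^k\le\frac{14}{15}|u|^k,
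\]
and consequently
\begin{equation}\label{povz}
|u|\,\E\big[|v'|^k+|w'|^k+|w|^k-|v|^k\big]\le-\tfrac1{15}|v|^{k+1}+C\big(|v|^k|w|+|w|^{k+1}\big).
\end{equation}
Using this when $|w|\le|v|$, and symmetry otherwise, we find
\begin{equation}\label{povz2}
\A_e|\cdot|^k\le-\tfrac1{30}\big(|v|^{k+1}+|w|^{k+1}\big)+C\big(|v|^k|w|+|v||w|^k\big).
\end{equation}
Suppose $\m_k(F)<\infty$. Let $g_R\in\mathcal C^1$ equal $t^{k/2}$ on $[0,R]$ and be affine beyond, and test \eqref{steady} with $\phi_R=g_R(|v|^2)$. Since $g_R$ is convex and increasing, and collisions do not increase the energy,
\[
\A_e\phi_R\le|u|\int_0^{|v|^2}\!\!\int_0^{|w|^2}g_R''(t+t')\d t\d t'\le C\big(|v|^k|w|+|v||w|^k\big).
\]
The right side is integrable against $F\otimes F$. Fatou's lemma gives $\iint F\otimes F\,\A_e|\cdot|^k\ge-C\mu\,\m_{k-2}(F)$, and \eqref{povz2} gives the bound on $\m_{k+1}(F)$. We conclude by induction from $k=3$.
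\end{proof}

\subsection{$L^2$ estimates}
The function $\eta(a)=a(1+e(a))/2$ is Lipschitz with $\frac12\le\eta'\le\eta/a\le1$. Its inverse $\alpha$ thus satisfies
\begin{equation}\label{alpha}
1\le\alpha(t)/t\le\alpha'(t)\le2 .
\end{equation}
Let $g^\sharp(n,a)$ be the integral of $g$ over the plane $w\cdot n=a$. The change of variable $t=\eta(u\cdot n)$ gives the Carleman representation
\begin{equation}\label{carleman}
\Q_e^+(f,g)(v')=\int f(v)k_g(v,v')\d v,\qquad k_g(v,v-tn)=\frac{\alpha(t)\alpha'(t)}{\pi t^2}\,g^\sharp\big(n,v\cdot n-\alpha(t)\big).
\end{equation}
Put $[g]^2=\int|\widehat g(\xi)|^2|\xi|^{-2}\d\xi$. By \eqref{alpha} and Plancherel's theorem,
\[
\|k_g(v,\cdot)\|_2^2\le8\pi^{-2}\iint|g^\sharp|^2\d a\d n=C[g]^2 .
\]
Hence, with a universal constant and for every $R>0$,
\begin{equation}\label{gain}
\|\Q_e^+(f,g)\|_2\le C\|f\|_1[g],\qquad[g]\le C\big(R^{1/2}\|g\|_1+R^{-1}\|g\|_2\big).
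\end{equation}

A steady state is the convolution of $\exp(-|v|)/(4\pi|v|)$ with $F+\mu^{-1}\Q_e(F,F)$, which has all moments finite. So $\nabla F\in\LL$, and $(1+|v|)^kF\in L^2$ for all $k$. Then \eqref{gain} shows that $F\in H^2$. This justifies the computations below.

\begin{propo}\label{bounds}
Let $F,G$ be steady states for a normalized pair $(e,\mu)$, and let $h=F-G$. With positive constants depending only on $D$ and $k$,
\[
\nu_F\ge c,\qquad\m_k(F)+\|F\|_2\le C,\qquad\m_k(h)+\|h\|_2\le C\|h\|_1 .
\]
\end{propo}

\begin{proof}
Here $\mu=1-e(1)\le1$, and Assumptions \ref{HYP} give
\begin{equation}\label{psi}
\frac{r^3}{9D}\mathbf 1_{r\ge1}\le\psi(r)\le\frac D4\,r^3\max\big(1,r^{\log_2D}\big).
\end{equation}
The lower bound, \eqref{energy} and Jensen's inequality control $\m_3(F)$. Lemma \ref{moments} then controls all moments. The upper bound, \eqref{energy} and the Cauchy--Schwarz inequality give $6\le C(\int F\nu_F)^{1/2}$. Since $\int F\nu_F\le2\nu_F(v)$ for every $v$, we get $\nu_F\ge c$. Multiplying \eqref{steady} by $F$ gives $c\|F\|_2\le\|\Q_e^+(F,F)\|_2$, and \eqref{gain} with $R$ large bounds $\|F\|_2$.

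With $S=(F+G)/2$, the difference solves
\begin{equation}\label{diff}
\nu_Sh-\mu\Delta h=\Q_e^+(S,h)+\Q_e^+(h,S)-S\nu_h .
\end{equation}
Multiply by $|v|^k\operatorname{sign}h$, with $k\ge3$. Kato's inequality and \eqref{povz} give $\m_{k+1}(h)\le C(\|h\|_1+\m_k(h))$, and interpolation gives $\m_{k+1}(h)\le C\|h\|_1$. Multiplying \eqref{diff} by $h$ instead, we obtain
\begin{equation}\label{L2h}
c\|h\|_2\le C[h]+\|\Q_e^+(h,S)\|_2+\|S\|_2\|\nu_h\|_\infty .
\end{equation}
As $h$ has zero mass, $\|\nu_h\|_\infty\le\m_1(h)$. The last bound now follows from \eqref{gain}.
\end{proof}

\section{Uniqueness}

\subsection{Constant restitution coefficient}
We first draw the consequences of Section 2 for the linear equation.

\begin{propo}\label{linear}
Let $e\in[0,1]$ be constant, let $S\in\LL$ be a probability density, and let $h\in\LL$ have zero mass, momentum and energy.
\begin{enumerate}
\item If $\mu\ge0$ and $\Lin_Sh+\mu\Delta h=0$, then $h=0$.
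\item Suppose that $e<1$, that $S$ and $h$ are radial, and that $6\mu\ge\zeta\,\m_3(S)$. If $\Lin_Sh+\mu\Delta h+\kappa\Delta S=0$ for some $\kappa\in\R$, then $h=0$ and $\kappa=0$.
\end{enumerate}
\end{propo}

\begin{proof}
For (1), test with $K_3*h$. Since $\Delta K_3=12|v|$, this gives
\[
\int S(w)\B_3(h;w)\d w=-12\mu\iint|u|\,h(v)h(w)\ge0,
\]
and Proposition \ref{H3} forces $h=0$.

For (2), let $J=|\cdot|^3*h$ and $\bar J=\int SJ$. Testing with $|v|^2$ gives $6\kappa=\zeta\bar J$. Next test with $K_4*h$, whose Laplacian is $-30J$. By Proposition \ref{H4},
\begin{equation}\label{closure}
30\mu\|h\|_*^2=\int S(w)\B_4(h;w)\d w-5\zeta\bar J^2\le\frac52\zeta\int S\,(J-\bar J)^2\le\frac52\zeta\int S\,(J-J(0))^2 .
\end{equation}
Let $\sigma_r$ be the uniform probability measure on the sphere of radius $r$. For $\rho\le r$,
\begin{equation}\label{shell}
\iint|u|^3\d\sigma_r(v)\d\sigma_\rho(w)=r^3+2r\rho^2+\frac{\rho^4}{5r}.
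\end{equation}
Hence $\|\sigma_r-\delta_0\|_*^2=\frac65r^3$. As $J$ is radial, $J(w)-J(0)$ is the scalar product of $h$ and $\sigma_{|w|}-\delta_0$ associated with $\|\cdot\|_*$. Thus $(J(w)-J(0))^2\le\frac65|w|^3\|h\|_*^2$, and \eqref{closure} implies
\[
5\zeta\,\m_3(S)\|h\|_*^2\le30\mu\|h\|_*^2\le3\zeta\,\m_3(S)\|h\|_*^2 .
\]
So $h=0$, and then $\kappa=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Existence is proved in \cite{GPV} for $e\in(0,1)$, and in Appendix B for $e=0$.

\step{First step: symmetry.}
Let $F$ be a steady state and $O$ an orthogonal matrix. Then $F\circ O$ is a steady state with the same energy. Proposition \ref{linear}(1), applied to $h=F-F\circ O$, shows that $F$ is radial. The right side of \eqref{shell} is at least $r^3+\rho^3$, so the energy balance gives
\begin{equation}\label{mu}
6\mu=\frac\zeta2\iint F(v)F(w)|u|^3\ge\zeta\,\m_3(F).
\end{equation}

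\step{Second step: uniqueness.}
Let $F,G$ be two steady states. Choose $\lambda$ so that $G_\lambda$ has the same energy as $F$. By \eqref{scaling}, $G_\lambda$ is a steady state for $\mu'=\mu/\lambda^3$. The functions $h=F-G_\lambda$ and $S=(F+G_\lambda)/2$ are radial and satisfy
\[
\Lin_Sh+\frac{\mu+\mu'}2\Delta h+(\mu-\mu')\Delta S=0 .
\]
Averaging \eqref{mu} for $F$ and for $G_\lambda$, we see that Proposition \ref{linear}(2) applies. It gives $h=0$ and $\mu'=\mu$. Hence $\lambda=1$ and $F=G$.

\step{Final step: non-degeneracy.}
Let $h$ be as in the statement. Since $F$ is radial, $h-h\circ O$ solves the same equation, and it has zero energy. So $h$ is radial by Proposition \ref{linear}(1). The function $\dot F=\operatorname{div}(vF)\in\LL$ is radial, with zero mass and non-zero energy. Differentiating \eqref{scaling} at $\lambda=1$ gives
\[
\Lin_F\dot F+\mu\Delta\dot F-3\mu\Delta F=0 .
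\]
Choose $t$ so that $h-t\dot F$ has zero energy. Proposition \ref{linear}(2), with $S=F$ and $\kappa=3t\mu$, gives $t=0$ and $h=0$.
\end{proof}

\subsection{Variable restitution coefficient}

\begin{proof}[Proof of Theorem \ref{variable}]
Suppose that the statement fails for some $D$. After scaling, there are normalized pairs $(e_j,\mu_j)$ with $e_j(1/j)-e_j(j)\le1/j$, each having two steady states $F_j\ne G_j$. Put
\[
S_j=\frac{F_j+G_j}2,\qquad h_j=\frac{F_j-G_j}{\|F_j-G_j\|_1}.
\]

\step{First step: passage to the limit.}
Along a subsequence, $e_j$ tends locally uniformly on $(0,\infty)$ to a constant $e_0\in[0,1]$, and $\mu_j\to\mu_0=1-e_0$. By Proposition \ref{bounds}, we may assume that $F_j,G_j,h_j$ converge to some $F,G,h\in\LL\cap L^2$, weakly in $L^2$ and against continuous functions of polynomial growth. For $\phi\in\mathcal C_c^\infty$ we have $\A_{e_j}\phi\to\A_{e_0}\phi$ locally uniformly, with a bound $C|u|$. So $F$ and $G$ solve \eqref{steady} for $(e_0,\mu_0)$. Moreover $h$ has zero mass and momentum, and $\Lin_{(F+G)/2}h+\mu_0\Delta h=0$.

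\step{Second step: $F=G$ and $h=0$.}
If $e_0<1$, this is Theorem \ref{main}. Let $e_0=1$, and denote by $\mathcal M_T$ the centred Maxwellian of unit mass and temperature $T$. Comparing $F$ and $G$ with the Maxwellians having their energies, we see from Proposition \ref{linear}(1) that both are Maxwellians.

Let $\psi_j$ be the function in \eqref{energy} for $(e_j,\mu_j)$. It can be written as $(2\mu_jr)^{-1}\int_0^r(1-e_j(t)^2)t^3\d t$, so the $\psi_j$ are locally Lipschitz, uniformly in $j$. We may thus assume that $\psi_j\to\psi$ locally uniformly. The limit satisfies \eqref{psi}, and $\psi(r)/r^3$ is non-decreasing. Consider the smooth function
\[
I(T)=\iint\mathcal M_T(v)\mathcal M_T(w)\psi(|u|)\d v\d w .
\]
The quotient $I(T)/T^{3/2}$ is positive and non-decreasing, so $I'>0$. By \eqref{energy}, the temperatures of $F$ and $G$ both solve $I(T)=6$. Hence $F=G=\mathcal M_T$.

Now $\Lin_{\mathcal M_T}\partial_T\mathcal M_T=0$. Choose $t$ so that $h-t\,\partial_T\mathcal M_T$ has zero energy. Then Proposition \ref{linear}(1) gives $h=t\,\partial_T\mathcal M_T$. Subtracting the identities \eqref{energy} for $F_j$ and $G_j$ gives $\iint h_j(v)S_j(w)\psi_j(|u|)=0$. In the limit this reads $tI'(T)=0$, so $h=0$.

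\step{Final step: strong convergence.}
We show that the three terms on the right of \eqref{L2h} tend to zero. The Fourier transforms of $h_j$ and $S_j-F$ tend to zero pointwise and are bounded in $L^\infty\cap L^2$. Therefore $[h_j]\to0$ and $[S_j-F]\to0$. Next, $\nu_{h_j}\to0$ locally uniformly, and $|\nu_{h_j}(v)|\le C\m_2(h_j)/|v|$ because $h_j$ has zero mass and momentum. So $\|\nu_{h_j}\|_\infty\to0$.

For the middle term, let $\alpha_j$ be the function in \eqref{alpha} for $e_j$, and let $\beta_0=(1+e_0)/2$. Then $\alpha_j(t)/t\to1/\beta_0$ boundedly. The non-negative function $\alpha_j'-\alpha_j/t$ has integral tending to zero on each $(0,R)$. Hence $\alpha_j'\to1/\beta_0$ in $L^1_{\rm loc}$. Fix $g\in\mathcal C_c^\infty$ and $R>0$. By dominated convergence in the variables $(v,t,n)$, the kernels $k_g$ of \eqref{carleman} associated with $e_j$ converge in $L^2(\{|v|<R\}\times\R^3)$. The corresponding operators converge in Hilbert--Schmidt norm. As $h_j\rightharpoonup0$ in $L^2$, it follows that
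\[
\|\Q_{e_j}^+(h_j\mathbf 1_{|v|<R},g)\|_2\longrightarrow0 .
\]
By \eqref{gain} and the bound on $\m_1(h_j)$,
\[
\limsup_j\|\Q_{e_j}^+(h_j,S_j)\|_2\le C[F-g]+C[g]/R .
\]
Let $R\to\infty$, and then let $g\to F$ in $L^1\cap L^2$. The right side tends to zero.

Thus $\|h_j\|_2\to0$. Since $\m_1(h_j)$ is bounded, $\|h_j\|_1\to0$. This contradicts $\|h_j\|_1=1$.
\end{proof}

\section*{Appendix A: Proof of Lemma \ref{key}}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

Throughout, $p=s-2+i\tau$ with $\tau>0$, and $a_\ell,b_\ell,m_\ell$ are evaluated at $p$ unless another argument is shown. We use $-\frac29x\le\sin x\le x$ for $x\ge0$; indeed the minimum of $\sin x/x$ is $-0.217\ldots$ Put $A_k=\arg(k+i\tau)$ for $k\ge0$. This sequence is decreasing and convex, $A_0=\pi/2$, and for $k\ge1$
\begin{equation}\label{Ak}
A_k-A_{k+1}=\arctan\frac{\tau}{k(k+1)+\tau^2}<\min\Big(\frac\tau{k(k+1)},\frac1{2\sqrt{k(k+1)}}\Big).
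\end{equation}

\step{First step: the phase of $m_\ell$.}
We have
\[
m_\ell=\prod_{k=\ell-s+1}^{\ell+s}\big(k-(-1)^{k+\ell+s}i\tau\big).
\]
If $\ell<s$, the factors with $|k|<s-\ell$ multiply to $i\tau\prod_{k=1}^{s-1-\ell}(k^2+\tau^2)$. Hence $m_\ell=i|m_\ell|\exp(-i\vartheta)$, where
\begin{align*}
\vartheta&=A_{s-\ell}-A_{s-\ell+1}+\dots+A_{s+\ell}&&(\ell\le3),\\
\tfrac\pi2-\vartheta&=(A_{\ell-s+1}-A_{\ell-s+2})+\dots+(A_{\ell+s-1}-A_{\ell+s})&&(\ell\ge4).
\end{align*}
For $\ell\le3$, convexity and monotonicity give
\begin{equation}\label{theta}
A_s\le\tfrac12(A_{s-\ell}+A_{s+\ell})\le\vartheta\le\tfrac\pi2 .
\end{equation}
For $\ell\ge4$, \eqref{Ak} gives $0<\frac\pi2-\vartheta<0.394$ if $s=3$, and $0<\frac\pi2-\vartheta<0.657$ if $s=4$. Then $\sin\vartheta>0.92$ and $\sin\vartheta>0.78$ respectively. In all cases $\Re(1/m_\ell)=\sin\vartheta/|m_\ell|>0$. For $X\in\mathbb C$ set
\[
\RR(X)=\frac{\Re(X/m_\ell)}{\Re(1/m_\ell)}=\frac{\Im(X\exp(i\vartheta))}{\sin\vartheta}=\Re X+\cot\vartheta\,\Im X .
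\]
We must prove that
\begin{equation}\label{goal}
\RR(a_\ell)+\RR(\beta^pb_\ell)\ \text{ is }<1\text{ if }s=3,\quad\text{and is }\le\tfrac78\text{ if }s=4 .
\end{equation}

\step{Second step: moduli.}
Since $|P_\ell|\le1$, we have $|a_\ell|\le a_0(s-2)$, where
\[
a_0(1)=\frac23\Big(1+\frac{\ep^2}{1+\ep}\Big),\qquad a_0(2)=\frac{1+\ep^2}2 .
\]
These are convex functions of $\ep$. Checking $\ep=0$ and $\ep=\frac12$, we find
\begin{equation}\label{mass}
a_0(1)+\tfrac13\beta\le1,\quad a_0(1)+\tfrac16\beta\le\tfrac{31}{36},\quad a_0(2)+\tfrac38\beta^2\le\tfrac78,\quad a_0(2)+\tfrac16\beta^2\le\tfrac23 .
\end{equation}
The classical formula for the Mellin transform of $P_\ell$ on $[0,1]$ reads
\[
b_0=\frac2{p+2},\qquad b_1=\frac2{p+3},\qquad b_{\ell+2}=\frac{p+1-\ell}{p+4+\ell}\,b_\ell .
\]
Thus $|b_{\ell+2}|\le|b_\ell|\le2/|s+i\tau|$. For $0\le x<y,z$, the Cauchy--Schwarz inequality gives
\[
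\frac{|x+i\tau|}{|y+i\tau||z+i\tau|}\le\frac1{\sqrt{y^2-x^2}+\sqrt{z^2-x^2}} .
\]
We apply this with the triples $(x,y,z)$ shown below. The remaining quotient in $b_4$ and $b_5$ has modulus at most one.
\[
\begin{array}{c|cccc}
&|b_2|&|b_3|&|b_4|&|b_5|\\\hline
s=3&(2,3,5):\ 0.294&(1,4,6):\ 0.205&(0,5,7):\ 1/6&(1,6,8):\ 0.145\\
s=4&(3,4,6):\ 0.256&(2,5,7):\ 0.178&(1,6,8):\ 0.145&(0,7,9):\ 1/8
\end{array}
\]
Each entry is an upper bound. In particular $|b_\ell|\le\frac16$ for $\ell\ge4$.

\step{Third step: $\ell\ge4$ and $\ell=0$.}
For $\ell\ge4$ use $\RR(X)\le|X|/\sin\vartheta$ and \eqref{mass}. The sum in \eqref{goal} is at most $\frac{31}{36}/0.92<1$ if $s=3$, and at most $\frac23/0.78<\frac78$ if $s=4$.

For $\ell=0$ we have $\vartheta=A_s$, so $\RR(X)=\Im((p+2)X)/\tau$. The sum in \eqref{goal} is then
\[
\frac1\tau\Big(\frac{2\ep^s}{1-\ep^2}\sin\big(\tau\log\tfrac1\ep\big)-2\beta^{s-2}\sin\big(\tau\log\tfrac1\beta\big)\Big)\le\Big(\frac13+\frac49\Big)\log2<0.54 .
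\]

\step{Fourth step: $\RR(a_\ell)\le a_0(s-2)$ for $1\le\ell\le3$.}
By \eqref{theta}, $0\le\cot\vartheta\le s/\tau$. Hence $\RR(a_\ell)$ is at most the larger of $\Re a_\ell$ and $Z=\Im((s+i\tau)a_\ell)/\tau$. Since $\Re a_\ell\le a_0(s-2)$ and $2/s\le a_0(s-2)$, it suffices to show that $Z\le2/s$. By continuity we may take $\ep>0$. Integration by parts gives
\[
\tau Z=\frac2{1-\ep^2}\Big(\ep^s\sin\big(\tau\log\tfrac1\ep\big)+\int_\ep^1\rho^s\sin\big(\tau\log\tfrac1\rho\big)\,\mathrm d\big[P_\ell(\chi(\rho))\big]\Big).
\]
As $\rho$ goes from $\ep$ to $1$, $\chi$ decreases from $1$ to $\chi_*=2\sqrt\ep/(1+\ep)$ and then increases back to $1$. The positive and negative variations of $P_\ell\circ\chi$ therefore both equal the total variation $U$ of $P_\ell$ on $[\chi_*,1]$. Since $\rho^s\log(1/\rho)\le0.368/s$,
\begin{equation}\label{Z}
Z\le\frac2{1-\ep^2}\Big(\ep^s\log\frac1\ep+\frac{11}9\cdot\frac{0.368}s\,U\Big).
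\end{equation}
Let $s=3$. If $\ep\le\frac15$, we use $U\le1+2/\sqrt5<1.9$ and get
\[
Z\le\tfrac{25}{12}(0.013+0.15\cdot1.9)<\tfrac23 .
\]
If $\ep\ge\frac15$, then $\chi_*\ge\sqrt5/3$ and $U\le1+\sqrt5/27<1.083$, so
\[
Z\le\tfrac83(0.087+0.15\cdot1.083)<\tfrac23 .
\]
For $s=4$, the right side of \eqref{Z} is at most $\frac34$ of its value for $s=3$. Hence $Z<\frac12$.

\step{Final step: the term $\beta^pb_\ell$ for $1\le\ell\le3$.}
By \eqref{mass} and the fourth step, it remains to prove that $Z'=\beta^{2-s}\RR(\beta^pb_\ell)$ is smaller than $\frac13$ if $s=3$, and smaller than $\frac38$ if $s=4$. We have
\[
Z'=\frac{|b_\ell|\sin(\omega_\ell-y)}{\sin\vartheta},\qquad y=\tau\log\tfrac1\beta\in[0,\tau\log2],\qquad\omega_\ell=\vartheta+\arg b_\ell .
\]
Explicitly,
\[
\omega_1=A_{s-1}-A_s,\qquad\omega_2=A_{s-2}-A_{s+1},\qquad\omega_3=A_{s-3}+A_{s-1}-A_s-A_{s+2},
\]
and all three are positive. By \eqref{theta}, $\sin\vartheta\ge\tau/|s+i\tau|$, so $|b_\ell|/\sin\vartheta\le2/\tau$.

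If $y\ge\omega_\ell$, then $\sin(\omega_\ell-y)\le\frac29y$, and $Z'\le\frac49\log2<\frac13$. Suppose now that $y<\omega_\ell$. Since $s(s-1)\ge s+2$, \eqref{Ak} shows that $A_{s-1}-A_s-A_{s+2}\le0$. This means that $\omega_2\le\vartheta$ and $\omega_3\le A_{s-3}$.
\begin{itemize}
\item For $\ell=1$, \eqref{Ak} gives $Z'\le2\omega_1/\tau<\frac13$.
\item For $\ell=2$, we get $Z'\le|b_2|<\frac13$.
\item For $\ell=3$, \eqref{theta} gives $\vartheta\ge A_{s-3}/2$, so $Z'\le2|b_3|\cos(A_{s-3}/2)$. This is at most $0.205\sqrt2<\frac13$ if $s=3$, and at most $0.356<\frac38$ if $s=4$.
\end{itemize}
This proves \eqref{goal} and the lemma.\qed

\section*{Appendix B: Existence of a steady state for $e=0$}

By \cite[Theorem 5.2]{GPV}, for each $j\ge2$ there is a steady state $F_j$ in the Schwartz class for the normalized pair $e=1/j$, $\mu=1-1/j$. Proposition \ref{bounds}, with $D=1$, bounds the $L^2$ norm and all the moments of $F_j$ uniformly. As in the first step of the proof of Theorem \ref{variable}, a subsequence converges weakly to a steady state for $e=0$ and $\mu=1$. The scaling \eqref{scaling} then gives one for every $\mu>0$.

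\end{document}
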